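# The preferential attachment graph is Hamiltonian if and only if m ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_m^n$ be the preferential attachment graph in which each new vertex brings $m$ edges. We determine exactly when it has a Hamilton cycle and when it has a perfect matching. For every fixed $m\ge4$ it is asymptotically almost surely Hamiltonian. For $m=3$, asymptotically almost surely every matching misses a positive fraction of the vertices. Hamiltonicity was previously known only for $m\ge 29{,}500$.

## 1. Introduction

We use the Bollobás–Riordan definition [5] of the Barabási–Albert model [2]. In the process $(G_1^t)$, vertex $t$ sends one edge. It goes to $s<t$ with probability $\deg(s)/(2t-1)$, and to $t$ itself with probability $1/(2t-1)$. The multigraph $G_m^n$ on $[n]$ is obtained from $G_1^{mn}$ by merging consecutive blocks of $m$ vertices. Loops count twice in degrees. A perfect matching is a matching of size $\lfloor n/2\rfloor$, and a.a.s. means with probability tending to 1.

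Frieze, Pérez-Giménez, Prałat and Reiniger [8] proved that $G_m^n$ a.a.s. has a perfect matching for $m\ge1{,}260$ (the journal version is quoted in [1] with $1{,}253$) and a Hamilton cycle for $m\ge29{,}500$. They showed that it a.a.s. has neither for $m\le2$, and asked for the thresholds, in particular whether $G_3^n$ is Hamiltonian. Acan [1] obtained the bounds 5 and 13 for the simpler uniform attachment model, which we do not treat. To our knowledge, the bounds of [8] have remained the best for preferential attachment.

**Theorem 1.**

(a) For every fixed $m\ge4$, $G_m^n$ is a.a.s. Hamiltonian.

(b) A.a.s. every matching of $G_3^n$ leaves at least $n/1000$ vertices uncovered.

Together with the case $m\le2$ from [8], this shows that **the threshold for both Hamilton cycles and perfect matchings is exactly $m=4$**. By contrast, the random 3-out graph is already Hamiltonian [4].

For (a), we set aside some edges, cover the remaining graph by $o(n)$ paths, and join the paths by Pósa rotations [12]. This outline follows Bohman and Frieze [4]. The paths come from the cavity method on the local limit, in the spirit of [7, 10, 13].

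There are two main new ingredients. The first is a variational inequality (Lemma 4) that controls all solutions of the cavity equations without solving them. For $m=4$ we apply it to five explicit test functions. The second is a way of reserving edges that allows sprinkling even though the source of each reserved edge is known in advance.

## 2. Preliminaries

### The interval representation

The following construction gives $G_m^n$ exactly [5]. Let $R_1<\dots<R_{mn}$ be the ordered values of $mn$ independent variables with density $2u$ on $[0,1]$, and let $R_0=0$. Vertex $i$ owns the interval $(R_{m(i-1)},R_{mi}]$. Given $R$, let the $U_t$ be independent and uniform on $[0,R_t]$. Edge $t$ joins $\lceil t/m\rceil$ to the owner of $U_t$.

### The local limit

In the *Pólya point tree* $(\mathcal T,o)$, each vertex has a position $u\in(0,1)$ and a type $(j,k)$. The root has type $(m,m)$ and position of density $2u$. Independently of the rest, a vertex of position $u$ and type $(j,k)$ receives these new neighbours:

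* $j$ *parents*, of type $(m,m+1)$, at independent uniform positions in $(0,u)$;
* *children*, of type $(m-1,m)$, at the points of a Poisson process on $(u,1)$ with intensity $Y/u$, where $Y\sim\mathrm{Gamma}(k,1)$.

Give vertex $i$ of $G_m^n$ the position $\sqrt{i/n}$. Then $G_m^n$ converges locally in probability to $\mathcal T$ as a marked graph. This is proved in [11] (model (A), with constant out-degree and $\delta=0$), extending [3]. It means that vertex averages of bounded local functions that are a.s. continuous in the marks converge in probability to their expectations at $o$.

We use the following standard consequences, which also hold with additional i.i.d. marks.

* **Mass transport.** $\mathbb E\sum_{w\sim o}\varphi(o,w)=\mathbb E\sum_{w\sim o}\varphi(w,o)$ for every isomorphism-invariant $\varphi\ge0$. Also $\mathbb E\deg(o)=2m$.
* **Local approximation.** A bounded measurable function of the tree, rooted at a vertex or a directed edge, can be approximated in $L^1$ by such local functions. If it has finitely many values, the approximations can have the same values.
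* **Few cycles.** A.a.s. every family of vertex-disjoint cycles in $G_m^n$ has $o(n)$ members.

### Profiles

The *branch* of a directed edge $v\to w$ is the component of $v$ after $vw$ is deleted. Suppose that each directed edge carries a bit determined by its branch. Let $\phi^\downarrow(u)$ be the probability that a parent at position $u$ sends 1, and let $\phi^\uparrow(u)$ be the corresponding probability for a child. Put
$$A(u)=\int_0^u\phi^\downarrow,\qquad \Lambda(u)=\int_u^1\phi^\uparrow,\qquad \alpha=\frac Au,\qquad\lambda=\frac\Lambda u .$$
We call $(A,\Lambda)$ a *profile*, for any measurable $\phi^\downarrow,\phi^\uparrow$ with values in $[0,1]$. Profiles form a compact convex set in the uniform norm.

By Poisson thinning, the number of ones that a vertex of type $(j,k)$ at $u$ receives from its new neighbours has the law of $N_{j,k}=N_{j,k}(\alpha,\lambda)$, where
$$\mathbb E(1-x)^{N_{j,k}}=(1-\alpha x)^j(1+\lambda x)^{-k}.\tag{1}$$
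Throughout, $p=1-\alpha$, $q=1/(1+\lambda)$ and $r=pq$. Thus
$$\mathbb P(N_{j,k}=0)=p^jq^k,\qquad \mathbb P(N_{j,k}=1)=j\alpha p^{j-1}q^k+k\lambda p^jq^{k+1}.\tag{2}$$

In Sections 3–6, $m\ge4$ is fixed.

## 3. There are no small obstructions

For a vertex set $S$ in a multigraph, let $N(S)$ be its external neighbourhood. A vertex of $N(S)$ is *private* if exactly one edge joins it to $S$. Call $S\ne\emptyset$ a *trap* if $|N(S)|\le2|S|$ and each vertex of $S$ has at most one private neighbour.

**Lemma 2.** There is $\rho\in(0,1/10)$ such that a.a.s. the following holds. If $H$ is a spanning subgraph of $G_m^n$ that contains $G_m^{\lfloor n/2\rfloor}$ and has minimum degree at least 4, then every trap of $H$ has at least $\rho n$ vertices.

*Proof.* Constants $C$ depend only on $m$. Let $S$ be a trap of size $k<\rho n$, and put $L=n/k$ and $j=\lfloor\sqrt{kn}\rfloor$. Since $S\cup N(S)$ spans at most $3mk$ edges, the $H$-degrees in $S$ sum to at most $6mk$.

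*At least half of $S$ lies outside $[j]$.* Fix $B\subseteq[j]$ of size $k'=\lceil k/2\rceil$. Each edge $t$ with $mj<t\le m\lfloor n/2\rfloor$ hits $B$ with conditional probability at least $2k'/t$. These lower bounds have sum $\mu\ge k'(\log L-4)$. If $X$ is the number of hits, then
$$\mathbb P(X\le6mk)\le10^{6mk}\,\mathbb E\,10^{-X}\le10^{6mk}e^{-0.9\mu}.$$
There are at most $(2e\sqrt L)^{k'}$ choices of $B$. The union bound is therefore $(CL^{-0.4})^{k'}$, whose sum over $k<\rho n$ is $o(1)$ for small $\rho$.

Now take the edges of $H$ meeting $S$ and delete the private neighbours. This gives a subgraph $K$ such that

* $K$ has between $k$ and $3k$ vertices, and $\ell\le3mk$ edges;
* all its degrees $d_i$ are at least 2;
* $d_i\ge3$ for at least $k/2$ vertices $i>j$.

We show that a.a.s. no such $K$ exists.

*The probability of a given $K$.* Prescribe $\ell$ edges $t\to s(t)$, $t\in E$, in $G_1^{mn}$. Let $y_s$ count the prescribed edges into $s$, and let $x_\tau$ count those with $s(t)\le\tau<t$. The probability that all occur is
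$$\prod_s y_s!\ \prod_{t\in E}\frac1{2t-1}\ \prod_{\tau\notin E}\Big(1+\frac{x_\tau}{2\tau-1}\Big).$$
This is the subgraph formula of Bollobás and Riordan [6]. In the last product, the factors with $\tau\le k$ contribute at most $\binom{\ell+k}{k}$. The others contribute at most $C\sqrt{(t\vee k)/(s(t)\vee k)}$ per edge. Moreover $\prod_E(2t-1)^{-1}\le e^k\prod_E(t\vee k)^{-1}$. Since $K$ has at most $m^{2\ell}$ lifts to $G_1^{mn}$,
$$\mathbb P(K\subseteq G_m^n)\le C^k\prod_{i\in K}d_i!\,(i\vee k)^{-d_i/2}.$$

*Summation.* Edge multiplicities are at most $m$. Counting pairings of half-edges therefore shows that at most $C^kk^\ell/\prod d_i!$ multigraphs have the given degrees. With $w_i=\min(1,k/i)$, each degree sequence contributes at most
$$C^k\prod_{i\in K} w_i^{d_i/2}\le C^kL^{-k/8}\prod_{i\in K} w_i .$$
Each vertex set supports at most $2^{6mk}$ degree sequences. Since $\sum_{i\le n}w_i\le k(1+\log L)$, the sum of $\prod w_i$ over vertex sets of a given size $v\in[k,3k]$ is at most $(e(1+\log L))^{3k}$. The expected number of subgraphs $K$ is thus at most $\big(C(1+\log L)^3L^{-1/8}\big)^k$. For small $\rho$, the sum over $k<\rho n$ is $o(1)$. ∎

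## 4. The cavity equations have no harmful solution

Define
$$f^\downarrow(\alpha,\lambda)=\mathbb P(N_{m,m+1}\le1),\qquad f^\uparrow(\alpha,\lambda)=\mathbb P(N_{m-1,m}\le1).$$
Given two profiles, a subscript $i\in\{1,2\}$ denotes evaluation at $(\alpha_i(u),\lambda_i(u))$. Write $N^{(i)}=N_{m,m}(\alpha_i,\lambda_i)$.

**Proposition 3.** Suppose that two profiles satisfy
$$A_{3-i}'=f_i^\downarrow,\qquad-\Lambda_{3-i}'=f_i^\uparrow\qquad(i=1,2),\tag{3}$$
together with $A_1\le A_2$, $\Lambda_1\le\Lambda_2$ and $A_2(1)<1$. Then
$$\delta:=\int_0^12u\Big[\mathbb E(2-N^{(2)})_+-2\,\mathbb P(N^{(1)}\ge3)\Big]du<0 .$$

Put $a=A_1(1)$, $b=A_2(1)$ and $s_i=A_i+\Lambda_i$. Thus $s_1(1)=a\le b=s_2(1)<1$.

### 4.1 A variational inequality

For $\sigma\ge\alpha$, set $\lambda=\sigma-\alpha$ and
$$F(\sigma,\alpha)=\mathbb E(2-N_{m,m})_+=2r^m+mqr^{m-1}(1-r).$$
Differentiating (1) gives
$$\partial_\sigma F=-mf^\downarrow,\qquad\partial_\alpha F=-m(f^\uparrow-f^\downarrow)\le0.$$
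For $0\le\sigma<\alpha$, extend $F$ linearly:
$$F(\sigma,\alpha)=F(\alpha,\alpha)+m(\alpha-\sigma)f^\downarrow(\alpha,0).$$
Since $f^\downarrow$ decreases in both arguments, $F$ is convex in $\sigma$ and nonincreasing in each of $\sigma$ and $\alpha$.

Keep the solution of (3) fixed. For nonnegative Lipschitz functions $\tilde s_1,\tilde s_2$, with $\tilde a=\tilde s_1(1)$ and $\tilde b=\tilde s_2(1)$, define
$$\Psi(\tilde s_1,\tilde s_2)=\sum_{i=1}^2\int_0^1\Big[2uF(\tilde s_i/u,\alpha_i)-2mA_i\tilde s_{3-i}'\Big]du+2m\tilde a\tilde b-2 .$$

**Lemma 4.** If $(\tilde a-a)(\tilde b-b)\ge0$, then $\delta\le\Psi(\tilde s_1,\tilde s_2)$.

*Proof.* We first show that $\delta=\Psi(s_1,s_2)$. We have
$$-2\cdot\mathbf 1_{N\ge3}=(2-N)_+-2+N\mathbf 1_{N\le2},$$
and (1) gives $\mathbb E[N^{(1)};N^{(1)}\le2]=m(\alpha_1f_1^\uparrow+\lambda_1f_1^\downarrow)$. By (3) and integration by parts, this last term contributes
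$$2m\int(\Lambda_1A_2'-A_1\Lambda_2')=2m\int(s_1A_2'-A_1s_2')=2mab-2m\int(A_1s_2'+A_2s_1')$$
to $\delta$, as required.

Let $d_i=\tilde s_i-s_i$. Convexity and (3) give
$$2uF(\tilde s_i/u,\alpha_i)\ge2uF(s_i/u,\alpha_i)-2mA_{3-i}'d_i.$$
Hence
$$\Psi(\tilde s_1,\tilde s_2)-\delta\ge-2m\int(A_2d_1+A_1d_2)'+2m(\tilde a\tilde b-ab)=2m(\tilde a-a)(\tilde b-b).\qquad∎$$

### 4.2 Constant test functions

For constant $s$,
$$\int_0^v2uF(s/u,0)\,du=2v^2(1+s/v)^{-m}.\tag{4}$$
Take $\tilde s_1\equiv\tilde a$ and $\tilde s_2\equiv\tilde b$. Since $\alpha_i\ge0$,
$$\Psi/2\le(1+\tilde a)^{-m}+(1+\tilde b)^{-m}+m\tilde a\tilde b-1.\tag{5}$$

Let $z=1-b>0$. As $A_2'\le1$, we also have $\alpha_2\ge1-z/u$. For $u\ge z$,
$$F(b/u,1-z/u)=2z^m+muz^{m-1}b.$$
Taking $\tilde b=b$ and using (4) on $[0,z]$ therefore gives
$$\Psi/2\le\big[(1+\tilde a)^{-m}+m\tilde ab-1\big]+z^{m-1}(z+mc),\qquad c=\tfrac13b(1-z^3).\tag{6}$$

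**The case $m\ge5$, $b\le1/4$.** Take $\tilde a=5/(4m)$ and $\tilde b=\max(b,\tilde a)$. Lemma 4 applies because $a\le b$. By (5), $\delta/2\le2(4/5)^5+5/16-1<0$.

**The case $m\ge5$, $b\ge1/4$.** Take $\tilde a=5(b^{-1/6}-1)/m$. Both terms of (6) are then nonincreasing in $m$, since $c\le b$. Hence
$$\delta/2\le6b^{5/6}-5b-1+z^5+\tfrac53z^4b(1-z^3).$$
The binomial series and $zb\le1/4$ give
$$\frac{\delta}{2z^3}\le-\Big(\frac5{12z}+.16+.087z+.055z^2\Big)+\Big(z^2+\frac5{12}(1-z^3)\Big).$$
On $(0,3/4]$ the first bracket decreases and the second increases. At $z=3/4$ the first exceeds $.811$ and the second is below $.804$. So $\delta<0$.

**The case $m=4$, $b\ge.6$.** Take $\tilde a=b^{-1/5}-1$. Then
$$\delta/2\le5b^{4/5}-4b-1+z^4+\tfrac43z^3b\le-z^2\Big(.4+.16z+.088z^2+.056z^3-\tfrac43z+\tfrac13z^2\Big).$$
The last bracket decreases on $[0,.4]$ and exceeds $.001$ at $z=.4$. So $\delta<0$.

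### 4.3 The remaining case: $m=4$ and $b\le.6$

**Step 1: $\alpha_1\le\alpha_2\le b$.** Let $c=4\,\mathbb P(N_{3,5}=1)$ and $d=5\,\mathbb P(N_{4,6}=1)$, evaluated at $(\alpha_1,\lambda_1)$. By (1) and (3),
$$u\,(f_1^\downarrow)'=c(\alpha_1-f_2^\downarrow)+d(\lambda_1+f_2^\uparrow).$$
Termwise comparison in (2) gives $d\ge\frac32r_1c$ and $f_2^\downarrow\le\frac43r_2f_2^\uparrow$. Since $r_2\le r_1$, the displayed expression is nonnegative. So $A_2$ is convex, and $A_1(u)\le A_2(u)\le bu$.

**Step 2: a bound for $\Psi$.** Let $\gamma_1,\gamma_2\ge0$ vanish on $[0,.4)$. On $[.4,1]$, let them be continuous, nondecreasing, and linear between consecutive multiples of $.1$. Put
$$\tilde s_i(u)=\tilde s_i(1)+\int_u^1\gamma_{3-i}.$$
For a constant $\beta\ge b$, let
$$h_i(u)=\max_{0\le\alpha\le\beta}\big[F(\tilde s_i(u)/u,\alpha)+4\alpha\gamma_i(u)\big].$$

For fixed $\alpha$, the function $uF(s/u,\alpha)$ is jointly convex in $(u,s)$ and nonincreasing in $s$. On each grid interval in $[.4,1]$, $\tilde s_i$ is concave and $u\gamma_i$ is convex. Hence $uh_i(u)$ is convex there, and the trapezoid rule overestimates its integral. Using (4) on $[0,.4]$, we obtain
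$$\Psi\le Q_1+Q_2+8\tilde a\tilde b-2,\tag{7}$$
where $\tau_i=.32\,(1+\tilde s_i(.4)/.4)^{-4}$ and
$$Q_i=\tau_i+.04h_i(.4)+.10h_i(.5)+.12h_i(.6)+.14h_i(.7)+.16h_i(.8)+.18h_i(.9)+.10h_i(1).$$

**Step 3: evaluating $h_i$.** Write $D=p+\sigma$ and $g=-\frac14\partial_\alpha F$. For $\alpha\le\sigma$,
$$F=\frac{p^3(2pD+4\sigma)}{D^5},\qquad g=\frac{\sigma p^2(3\sigma-2p+2pD)}{D^6}.$$
For $\alpha\ge\sigma$,
$$F=2p^3(1+\alpha)+4(\alpha-\sigma)p^3(1+3\alpha),\qquad g=3\alpha p^2(5\alpha-4\sigma).$$
In the second range, $g$ is log-concave in $\alpha$. In the first, $\partial_\alpha g$ has the sign of
$$15r^3+(5\sigma-30)r^2+(18-3\sigma)r-3,$$
where $r=p/D\ge1-\sigma$ decreases with $\alpha$. This cubic increases in $r$ when $.6\le\sigma\le6$. It is positive on $[.4,1]$ for $\sigma=1/6$ and $\sigma=.6$, and hence for all $\sigma$ in between.

Thus $g$ is unimodal in $\alpha\in[0,.6]$ whenever $1/6\le\sigma\le6$. The maximum defining $h_i$ is then attained either at $\beta$ or at the least $\alpha$ with $g\ge\gamma_i$. When $\gamma_i=0$, it is attained at $0$ for every $\sigma$. Only one entry below has $\sigma<1/6$ and $\gamma_i>0$, namely $\sigma=.14$, $\gamma_i=.08$. There $g=\sigma\,\mathbb P(N_{3,5}=1)\le\sigma(1-e^{-5\sigma})<.08$ on $[0,\sigma]$, so the same rule applies.

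**Step 4: five test pairs.** We use pairs numbered $j=0,\dots,4$, with $\beta=.34,\ .42,\ .51,\ .60,\ .60$ respectively. The table gives $h_i(u)$, $\tau_i$ and $Q_i$, all rounded up. The approximate maximizing $\alpha$ is shown in parentheses when it is nonzero.

| $j$ | $i$ | $\tilde s_i(1)$ | $\gamma_i$ on $[.4,1]$ | $u=.4$ | $.5$ | $.6$ | $.7$ | $.8$ | $.9$ | $1$ | $\tau_i$ | $Q_i$ |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
| 0 | 1, 2 | .27 | $\min(.12,.2u)$ | .331 | .475 | .621 (.11) | .757 (.11) | .885 (.15) | 1.005 (.21) | 1.118 (.27) | .0277 | .7033 |
| 1 | 1 | .20 | $\min(.10,.2u)$ | .448 | .616 | .775 | .924 | 1.062 (.11) | 1.192 (.24) | 1.310 (.21) | .0395 | .8569 |
| 1 | 2 | .34 | $\min(.14,.2u)$ | .252 (.12) | .375 (.10) | .505 (.19) | .639 (.28) | .751 (.25) | .859 (.26) | .962 (.29) | .0202 | .5889 |
| 2 | 1 | .14 | $.08$ | .607 | .792 | .958 | 1.107 | 1.244 (.14) | 1.378 (.18) | 1.497 (.16) | .0571 | 1.0273 |
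| 2 | 2 | .42 | $.18u$ | .206 (.51) | .291 (.26) | .398 (.20) | .509 (.25) | .623 (.31) | .739 (.37) | .857 (.42) | .0145 | .4893 |
| 3 | 1 | .09 | $0$ | .826 | 1.012 | 1.172 | 1.312 | 1.436 | 1.548 | 1.651 | .0843 | 1.2164 |
| 3 | 2 | .51 | $.22u-.04$ | .159 | .242 | .328 (.06) | .421 (.25) | .519 (.36) | .620 (.43) | .723 (.48) | .0120 | .4078 |
| 4 | 1 | .06 | $0$ | 1.020 | 1.194 | 1.339 | 1.463 | 1.573 | 1.672 | 1.764 | .1116 | 1.3664 |
| 4 | 2 | .60 | $.23u-.06$ | .113 | .179 | .250 | .333 (.60) | .423 (.60) | .517 (.56) | .613 (.57) | .0082 | .3293 |

By (7), pair $j$ satisfies $\Psi\le-x_j$ whenever $b$ is at most its $\beta$, where
$$(x_0,\dots,x_4)=(.0102,\ .0102,\ .0130,\ .0086,\ .0163).$$

If $b\le.27$, apply Lemma 4 to pair 0. Otherwise $b$ lies between the values of $\tilde b$ for two consecutive pairs $j$ and $j+1$, and both bounds are valid. Take the convex combination of these pairs, with weights $1-t$ and $t$, that has $\tilde b=b$. The functional $\Psi-8\tilde a\tilde b$ is convex, so Lemma 4 gives
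$$\delta\le-(1-t)x_j-tx_{j+1}+8t(1-t)|\Delta\tilde a\,\Delta\tilde b| ,$$
where $\Delta$ denotes the difference between the two pairs.

The four values of $8|\Delta\tilde a\,\Delta\tilde b|$ are $.0392$, $.0384$, $.036$ and $.0216$, all below $.04$. Each product $x_jx_{j+1}$ exceeds $10^{-4}$, so
$$(1-t)x_j+tx_{j+1}>.02\sqrt{t(1-t)}\ge.04\,t(1-t).$$
Hence $\delta<0$. This proves Proposition 3. ∎

## 5. A cover by few paths, with edges in reserve

Call vertex $i$ *old* if $i\le(1-\rho/2)n$, and *young* otherwise. A young vertex is *spare* if it has degree $m+1$ and exactly one edge to an old vertex. A *centre* is a spare vertex whose other $m$ edges go to $m$ distinct spare vertices. A centre and these $m$ neighbours form a *gadget*.

The root of $\mathcal T$ is a centre with positive probability. Indeed, it suffices that the root has one old parent and one child, and that the same holds for this child and for each young parent.

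Declare each vertex *active* independently with probability $\varepsilon$. In every gadget with an active centre, delete the $m+1$ edges to old vertices. Call these edges *reserved*, and call the remaining graph $G_\varepsilon$. Lemma 2 applies to every graph between $G_\varepsilon$ and $G_m^n$. The local limit $\mathcal T_\varepsilon$ of $G_\varepsilon$ is obtained from $\mathcal T$ by the same rule.

**Proposition 5.** There is $\varepsilon>0$ such that a.a.s. the vertices of $G_\varepsilon$ can be covered by $o(n)$ vertex-disjoint paths.

*Proof.* **Step 1: a fractional 2-matching.** Give the edges of $\mathcal T$ independent weights $W$, uniform on $[1,1+\eta]$, where $0<\eta<1/10$. For a nonnegative function $X$ on the directed edges of $\mathcal T_\varepsilon$, let $(\mathcal RX)_{v\to w}$ be the second largest element of the multiset
$$\{0,0\}\cup\{W_{xv}-X_{x\to v}:x\sim v,\ x\ne w\}.$$
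The map $\mathcal R$ reverses order. Starting from $0$, its even iterates increase to a limit $X^-$ and its odd iterates decrease to a limit $X^+$. These limits are functions of the branches of $\mathcal T_\varepsilon$, and they satisfy $X^-\le X^+$ and $X^\pm=\mathcal RX^\mp$.

Define
$$M(v,w)=\mathbf 1\{W_{vw}>X^-_{v\to w}+X^+_{w\to v}\}.$$
Equality here has probability zero, since the two messages do not depend on $W_{vw}$. Therefore $M(v,\cdot)$ selects the two largest positive values of $W_{vw}-X^+_{w\to v}$, or all positive values if there are fewer than two. Likewise $M(\cdot,v)$ selects the two largest positive values of $W_{vw}-X^-_{w\to v}$. So $M$ is a digraph with all in-degrees and out-degrees at most 2. Put
$$\Delta(\varepsilon,\eta)=2-\mathbb E\sum_wM(o,w)\ge0.$$
We will show that $\inf_\eta\Delta(\varepsilon,\eta)=0$ for some $\varepsilon>0$.

**Step 2: passing to bits.** For $\theta\in[1/2,3/4]$, let
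$$I_{v\to w}=\mathbf 1\{X^+_{v\to w}<1-\theta\},\qquad J_{v\to w}=\mathbf 1\{X^-_{v\to w}<\theta\}.$$
Then $I\le J$. Let $N_I(v)$ and $N_J(v)$ be the sums of the incoming bits at $v$. We omit the argument when $v=o$.

Call $v$ *regular* if no message $X^\pm$ on an edge at $v$, in either direction, lies within $\eta$ of $\theta$ or $1-\theta$. By averaging over $\theta$ and dominated convergence, we can choose $\theta$ so that
$$\mathbb E[\deg_{\mathcal T}(o);\ o\text{ is not regular}]=o_\eta(1),$$
where $o_\eta(1)\to0$ as $\eta\to0$. By mass transport, edges with an irregular endpoint contribute $o_\eta(1)$ to all expectations below.

At a regular $v$, we have $I_{x\to v}=1$ exactly when $W_{xv}-X^+_{x\to v}\ge\theta$. Similarly, $J_{x\to v}=1$ exactly when $W_{xv}-X^-_{x\to v}\ge1-\theta$. Consequently,
$$J_{v\to w}=\mathbf 1\Big\{\sum_{x\ne w}I_{x\to v}\le1\Big\},\qquad I_{v\to w}=\mathbf 1\Big\{\sum_{x\ne w}J_{x\to v}\le1\Big\},\tag{8}$$
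and
$$\sum_wM(v,w)I_{w\to v}=\min(2,N_I(v)),\qquad\sum_wM(w,v)J_{w\to v}=\min(2,N_J(v)).$$
Moreover, $M(v,w)=1$ if $J_{v\to w}=I_{w\to v}=1$, and $M(v,w)=0$ if both bits vanish. Thus
$$M(v,w)=M(v,w)I_{w\to v}+M(v,w)J_{v\to w}-I_{w\to v}J_{v\to w}.$$
Sum over $w$ and take expectations, using mass transport for the middle term. By mass transport and (8), the sum of the products $I_{w\to o}J_{o\to w}$ has mean $\mathbb E[N_J;N_J\le2]+o_\eta(1)$, and by (8) alone it has mean $\mathbb E[N_I;N_I\le2]+o_\eta(1)$. The second expression gives
$$\Delta(\varepsilon,\eta)=\mathbb E(2-N_J)_+-2\,\mathbb P(N_I\ge3)+o_\eta(1).\tag{9}$$

**Step 3: an obstruction must be large.** For a vertex set $S$ of $G_\varepsilon$, let $d_S(w)$ count the edges from $w$ to $S$, and put
$$\operatorname{val}(S)=2|S|-\sum_w\min(2,d_S(w)).$$
An inclusion-minimal set of positive value is a trap. Indeed, it has $|N(S)|<2|S|$, and removing a vertex with two private neighbours would not lower its value. By Lemma 2, a.a.s. every set of positive value has at least $\rho n$ vertices.

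In $\mathcal T_\varepsilon$, take $S=\{v:N_J(v)\le1\}$. Suppose that $v\in S$ and $w\sim v$ are regular and that $N_I(w)\le2$. Then (8) gives $I_{v\to w}=1$, and hence $J_{w\to v}=1$. By mass transport,
$$\mathbb E\min(2,d_S(o))\le2\,\mathbb P(N_I\ge3)+\mathbb E[N_J;N_J\le1]+o_\eta(1).$$
With (9), this gives
$$\mathbb E\big[2\cdot\mathbf 1_{o\in S}-\min(2,d_S(o))\big]\ge\Delta(\varepsilon,\eta)-o_\eta(1).$$
If the left side is positive, then $\mathbb P(o\in S)\ge\rho$. Otherwise a local approximation of $S$ would a.a.s. give a set in $G_\varepsilon$ with positive value and fewer than $\rho n$ vertices.

**Step 4: letting $\varepsilon\to0$.** Suppose that $\inf_\eta\Delta(\varepsilon,\eta)>0$ for every $\varepsilon>0$. Let $\varepsilon\to0$ along a sequence, with $\eta\to0$ sufficiently fast. Steps 2 and 3 give
$$\mathbb P(N_J\le1)\ge\rho,\qquad\mathbb E(2-N_J)_+-2\,\mathbb P(N_I\ge3)\ge0.\tag{10}$$

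For a directed edge $v\to w$ of $\mathcal T$, recompute its two bits after deactivating all vertices outside its branch and all vertices within distance 3 of $v$. The new bits are functions of the branch in $\mathcal T$. With probability tending to 1, no vertex in a fixed ball around $o$ is active, so the old and new bits agree near $o$.

Let $(A_1,\Lambda_1)$ and $(A_2,\Lambda_2)$ be the profiles of the new $I$-bits and $J$-bits. The first is pointwise at most the second. Pass to a subsequence along which both converge uniformly.

With probability tending to 1, the new bits satisfy (8) in both directions on the edge from $o$ to its first parent. The two branches of this edge have types $(m-1,m)$ and $(m,m+1)$. The positions of its endpoints have densities $2u$ and $2(1-u)$, both positive on $(0,1)$. By (1), the errors in the equations (3) therefore tend to zero in measure. So the limiting profiles satisfy (3).

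Both inequalities in (10) pass to the limit. The first shows that $A_2(1)<1$, since otherwise $\alpha_2\equiv1$ and $N^{(2)}\ge m$. The second says that $\delta\ge0$. This contradicts Proposition 3.

**Step 5: returning to the finite graph.** Fix $\varepsilon>0$ with $\inf_\eta\Delta(\varepsilon,\eta)=0$. Approximate $M$ by a local rule, and discard all arcs at any vertex whose in-degree or out-degree exceeds 2. Apply this rule to $G_\varepsilon$, using only edges with tree-like neighbourhoods, and average the two directions of each edge. Since $\Delta$ and the approximation error can be made arbitrarily small, the linear program
$$\max\sum_ex_e\quad\text{subject to}\quad0\le x_e\le1,\quad\sum_{e\ni v}x_e\le2$$
on the underlying simple graph a.a.s. has value $n-o(n)$.

Take an extreme optimal solution. It has at most as many fractional edges as there are tight vertices meeting them. Each such vertex meets at least two fractional edges. Hence the fractional edges form vertex-disjoint cycles, and their values sum to 1 at each vertex of these cycles.

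Replace each such cycle by a maximum matching of it, losing at most $1/2$. There are $o(n)$ cycles, so we obtain a subgraph of maximum degree 2 with $n-o(n)$ edges. Deleting one edge from each of its $o(n)$ cycles gives the path cover. ∎

## 6. Proof of Theorem 1(a)

Let $\kappa(H)$ be the least number of edges whose addition makes $H$ Hamiltonian. With $\varepsilon$ as in Proposition 5, a.a.s. $\kappa(G_\varepsilon)=o(n)$.

**Rotations.** Suppose that $\kappa(H)=k\ge1$. Call a Hamilton path of the complete graph *optimal* if exactly $k-1$ of its edges are missing from $H$. Such paths exist, and no Hamilton path has fewer missing edges.

Fix one end of an optimal path $P$, and let $y$ be the other end. Let $yw\in H$, where $w$ is neither $y$ nor its predecessor, and let $w^+$ be the successor of $w$. A *rotation* replaces $ww^+$ by $wy$ and makes $w^+$ the new end. Optimality forces $ww^+\in H$, and the new path is again optimal.

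The set $S$ of ends obtainable by repeated rotations is a trap. First, a deleted edge always has an endpoint in $S$. So a vertex outside $S$ with no $P$-neighbour in $S$ keeps its path neighbours throughout, and therefore cannot be adjacent to $S$ in $H$. This is Pósa's argument, and it gives $|N(S)|\le2|S|$.

Second, when $y$ is the end, each neighbour $w\notin S$ other than its predecessor is also adjacent to $w^+\in S\setminus\{y\}$. So $y$ has at most one private neighbour. A similar observation is used in [9].

**The remaining randomness.** Fix $\xi>0$. In the interval representation, the expected number of pairs of points $R_t$ within distance $c/n$ is at most $2m^2cn$. Choose $c>0$ so small that, with probability at least $1-\xi$, at most $\rho n/4$ vertices own intervals shorter than $c/n$. We work on this event.

Condition on $R$, the active vertices, the indices of the reserved edges, and all $U_t$ for the other edges. Whether an edge is reserved does not depend on where in the old part any edge lands. So the hidden $U_t$ are independent and uniform on the union of the old intervals. Any set of at least $\rho n$ vertices contains at least $\rho n/5$ old vertices with intervals of length at least $c/n$. Each hidden edge therefore hits such a set with probability at least $c'=c\rho/5$.

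By local convergence there are a.a.s. $\Omega(n)$ gadgets with active centres. Each meets a bounded number of others, so we can select $\Omega(n)$ disjoint ones. We process them in turn, adding exposed edges to the current graph $H$, which starts as $G_\varepsilon$.

**One trial.** Suppose that $k=\kappa(H)\ge1$, and let $v$ be the centre of the next gadget. All $H$-neighbours of $v$ belong to this gadget, because reserved edges end at old vertices. Assume for now that the traps encountered have size at least $\rho n$.

Choose an optimal path and form its set of rotation ends. Expose the reserved edge of $v$. With probability at least $c'$, it hits a vertex $y$ of this set. Take an optimal path ending at $y$, and let $v^+$ be the successor of $v$ on it. Replace $vv^+$ by $vy$, leaving the path unchanged if $v^+=y$.

If $vv^+\notin H$, then $\kappa$ has decreased. Otherwise $v^+$ belongs to the gadget, and its reserved edge is still hidden. Unless $\kappa$ has already decreased, the new path is optimal for $H+vy$ and ends at $v^+$. Fix $v^+$, rotate the other end, and expose the reserved edge of $v^+$. With probability at least $c'$, it hits a rotation end. This closes a Hamilton cycle with at most $k-1$ missing edges, so again $\kappa$ decreases.

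Call a trial successful if $\kappa$ decreases, if $\kappa$ is already 0, or if a trap smaller than $\rho n$ is encountered. Each trial succeeds with conditional probability at least $c'^2$, so a.a.s. there are $\Omega(n)$ successes. By Lemma 2, a.a.s. no small trap is encountered. Since $\kappa$ starts at $o(n)$, it reaches 0.

Thus $G_m^n$ is Hamiltonian with probability at least $1-\xi-o(1)$, and $\xi$ was arbitrary. ∎

## 7. Proof of Theorem 1(b)

Let $m=3$. We construct a fractional vertex cover of average weight less than $1/2$.

By Schauder's fixed point theorem, there is a profile satisfying
$$A'=p^3q^4,\qquad-\Lambda'=p^2q^3.\tag{11}$$
The right sides are $\mathbb P(N_{3,4}=0)$ and $\mathbb P(N_{2,3}=0)$. Differentiation gives
$$ur'=q(1-r),\qquad u\alpha'=qr^3-\alpha.\tag{12}$$

**Lemma 6.** $r(1)>.794$.

*Proof.* If $\Lambda(0)=0$, then (11) forces both $\alpha\equiv1$ and $A'\equiv0$, which is impossible. So $q$, $r$ and $\alpha$ tend to 0 as $u\to0$. Since $\alpha'<0$ whenever $\alpha\ge1/2$, we have $0<\alpha\le1/2$ throughout. By (12), $r$ is strictly increasing. Using it as the independent variable,
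$$r(1-r)\frac{d\alpha}{dr}+\alpha-\alpha^2=r^4.$$

Let $\Gamma(r)=r^4/(5-3.86r)$. For $0<r\le.794$, we have $\Gamma<.2054$ and
$$r(1-r)\Gamma'+\Gamma-\Gamma^2-r^4=\frac{r^5\,(3.16-3.3196r-r^3)}{(5-3.86r)^2}>0 .$$
In this range $Z=\Gamma-\alpha$ satisfies $r(1-r)Z'+(1-\Gamma-\alpha)Z>0$. Hence $Z'>0$ wherever $Z\le0$. Since $Z(0+)=0$, it follows that $Z>0$.

At $u=1$ we have $q=1$, so $\alpha=1-r$. If $r(1)\le.794$, then at this point $.206\le\alpha<\Gamma<.2054$, a contradiction. ∎

**Messages.** In the branch of $v\to w$, give each vertex at depth $t$ the value $A'(u)$ if it is reached as a parent, and $-\Lambda'(u)$ if it is reached as a child. Propagate these values towards $w$ by
$$x_{v\to w}=\prod_{y\sim v,\ y\ne w}(1-x_{y\to v}).\tag{13}$$
By (11) and multilinearity, the resulting values on $v\to w$ form a bounded martingale in $t$. Here the filtration reveals the positions and types to depth $t$. The limits $x_{v\to w}$ are functions of the branches and satisfy (13). Their conditional means are $A'(u)$ for a parent and $-\Lambda'(u)$ for a child.

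**The cover.** Given $\mathcal T$, let $N_v$ be a sum of independent Bernoulli variables with means $x_{y\to v}$, $y\sim v$. Put
$$c(v)=\tfrac12\,\mathbb E[\min(2,N_v)\mid\mathcal T].$$
For an edge $vw$, let $B_v$ and $B_w$ be the corresponding independent sums with that edge omitted. By (13), we may couple
$$N_v=B_v+\mathbf 1_{B_w=0},\qquad N_w=B_w+\mathbf 1_{B_v=0}.$$
In every case $\min(2,N_v)+\min(2,N_w)\ge2$. Hence $c(v)+c(w)\ge1$.

Given only the position of the root, $N_o$ has the law of $N_{3,3}$. By (2) and (12),
$$\mathbb E\,c(o)=1-\int_0^1u\big[2r^3+3qr^2(1-r)\big]du=1-\int_0^1(u^2r^3)'\,du=1-r(1)^3<.49944 .$$

Approximate $c$ by a continuous local function $\hat c$ with values in $[0,1]$. At each vertex $v$, add $\max_{w\sim v}(1-\hat c(v)-\hat c(w))_+$. This gives a local fractional vertex cover of every graph. By mass transport, the mean correction on $\mathcal T$ is at most $\mathbb E[(1+\deg o)\,|c(o)-\hat c(o)|]$, which can be made arbitrarily small.

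So $G_3^n$ a.a.s. has a fractional vertex cover of total weight at most $.4995n$. Every matching then has at most $.4995n$ edges and leaves at least $n/1000$ vertices uncovered. ∎
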